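\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\FL}{\mathfrak{L}}
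\newcommand{\FB}{\mathfrak{B}}

\begin{document}
\begin{center}
{\LARGE\bf Rigidity of minimal surfaces of constant negative curvature in symmetric spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\noindent{\bf Abstract.}
We prove that a closed minimal surface of constant negative curvature in a locally symmetric space, of any rank and any type, is totally geodesic. We also determine the negative constants that occur as the curvature of a local minimal surface in a given symmetric space: they are exactly the curvatures of its totally geodesic hyperbolic planes. Both results hold for harmonic maps of constant energy density. The proof describes all such maps by a compact moduli space defined by polynomial equations, and uses its real points to continue holomorphic differentials across the ideal boundary.

\section{Introduction}

Minimal surfaces of constant curvature give a basic test of how a symmetric space restricts its minimal submanifolds. In real space forms their classification was completed by Bryant \cite{Bryant}, who showed in particular that those of negative curvature are totally geodesic. For other symmetric spaces, most of the work concerns positive curvature. Constantly curved minimal $2$-spheres in $\C P^n$ belong to the Veronese sequence \cite{BO,BJRW}. This rigidity fails in rank two: Chi, Xie and Xu \cite{CXX} found large moduli spaces of nonhomogeneous examples in the complex hyperquadric. Jie and Jiao \cite{JJ} have recently carried the classification there further.

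Much less is known for negative curvature. Kenmotsu and Masuda \cite{KM} treated complex space forms of dimension two. In higher rank, the results known to us concern holomorphic curves in bounded symmetric domains, a subject taken up by Clozel and Ullmo \cite{CU} in connection with modular correspondences. Mok \cite{Mok} proved that holomorphic isometries of the Poincar\'e disc into such domains are algebraic. He also showed that they need not be totally geodesic, the simplest example being
\begin{equation}\label{root}
\HH\to\HH\times\HH,\qquad z\mapsto(\sqrt z,\ i\sqrt z).
\end{equation}
Chan and Mok \cite{CM} proved that they are asymptotically totally geodesic, and that the equivariant ones are totally geodesic. These arguments start from a holomorphic map, and do not apply to a general minimal surface. Two questions remain.

\smallskip
{\bf Problem 1.} {\em Is a closed minimal surface of constant negative curvature in a locally symmetric space totally geodesic?}

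\smallskip
{\bf Problem 2.} {\em Which negative constants are the curvature of a minimal surface in a given symmetric space?}

\smallskip
We answer both. Throughout, $N$ is a simply connected Riemannian symmetric space, possibly reducible, and $\HH=\{z=x+iy:y>0\}$ carries the metric $|dz|^2/y^2$.

\begin{theorem}\label{main1}
Let $\Sigma$ be a complete hyperbolic surface of finite area. Let $f:\HH\to N$ be a harmonic map of constant energy density, equivariant with respect to a homomorphism $\pi_1(\Sigma)\to\Isom(N)$. Then $f$ is totally geodesic.

In particular, every closed minimal surface of constant negative curvature in a locally symmetric space is totally geodesic.
\end{theorem}

Equivariant harmonic maps exist in abundance when $N$ is of noncompact type. For closed $\Sigma$, every reductive representation has one \cite{Corlette}, and these maps correspond to Higgs bundles. The theorem says that the Higgs field has constant norm only when the map is totally geodesic.

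Example \eqref{root} shows that the local statement must be weaker. What survives is the following.

\begin{theorem}\label{main2}
Let $f$ be a harmonic map of constant positive energy density from a connected open subset of $\HH$ to $N$. Then $f$ extends to such a map on all of $\HH$. For every bounded interval $I\subset\R$,
\begin{equation}\label{mean}
\lim_{\delta\to0}\frac1{\log(1/\delta)}\int_\delta^1\!\int_I|\nabla df|^2\,dx\,\frac{dy}y=0 .
\end{equation}
Moreover, after composition with suitable isometries of $\HH$ and $N$, it converges to a totally geodesic map of the same energy density.

Consequently, $N$ contains a minimal surface of constant curvature $K<0$ if and only if it contains a totally geodesic plane of curvature $K$.
\end{theorem}

There are only finitely many such values, and they can be listed. For instance, the noncompact dual of the hyperquadric $Q_n$, $n\ge4$, admits exactly four (Example~\ref{ex-quadric}). Theorem~\ref{main1} also has an analogue for complex hyperbolic manifolds (Corollary~\ref{ball}).

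The main idea is as follows. Constancy of the energy density makes the jet of $f$ satisfy an algebraic differential equation, and \emph{every} real solution of this equation is defined on all of $\HH$. Suppose a holomorphic differential $q$ is built rationally from the jet. Since $q$ and $\bar q$ are algebraically independent of each other, we can move $q$ slightly in the imaginary direction while staying among real solutions. This continues $q$ across the boundary of $\HH$, which is impossible for a recurrent map unless $q=0$. Enough differentials vanish in this way to force total geodesy.

Several ingredients are classical. The jet identities are a nonlinear form of those used by Bryant \cite{Bryant}. Treating $z$ and $\bar z$ as independent variables goes back to Calabi \cite{Calabi}, and was used for algebraicity and independence results in \cite{Umehara,Mok}. The spectral parameter and the notion of finite uniton number are due to Uhlenbeck \cite{Uhlenbeck}, and our gauge is that of \cite{DPW}. The lattice argument in Section~\ref{sec-rat} is modelled on the theory of irregular singularities \cite{Katz}. The last step uses the gradient structure of Nahm's equations, as in \cite{Kronheimer}. What we need from these sources is proved below.

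The paper is organized as follows. Section~\ref{sec-pre} fixes notation. The moduli space is constructed in Section~\ref{sec-mod}. Section~\ref{sec-van} proves the vanishing theorem for differentials, and Section~\ref{sec-rat} deduces from it that recurrent maps are rational. These maps are classified in Section~\ref{sec-class}. Section~\ref{sec-prob} settles {\bf Problem 1} and {\bf Problem 2}.

\section{Preliminaries}\label{sec-pre}

\subsection{Harmonic maps into symmetric spaces.}
Write $N=G/H$, where $G$ is the group generated by transvections and $H$ is the compact connected isotropy group of a point $o$. Let $\fg=\mathfrak h\oplus\fp$ be the Cartan decomposition. We extend the metric of $\fp$ to a complex bilinear form $\langle\,,\rangle$. The de Rham decomposition gives
\[
\fg=\fp_0\oplus\fg_c\oplus\fg_n,
\]
where $\fp_0$ is central, and $\fg_c$, $\fg_n$ are the semisimple ideals of compact and noncompact type.

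Let $f$ be a harmonic map from a connected open subset of $\HH$ to $N$. It is real analytic. Its frame bundle
\[
\cP=\{(z,g):gH=f(z)\}
\]
is a connected principal $H$-bundle with a connection, given by the $\mathfrak h$-part of $g^{-1}dg$. The $\fp$-part is $\theta\,dz+\bar\theta\,d\bar z$, where $\theta:\cP\to\fp_\C$ is equivariant. Let $\partial,\bar\partial$ be the horizontal lifts of $\partial_z,\partial_{\bar z}$. The Maurer--Cartan equation and harmonicity read
\begin{equation}\label{harm}
\bar\partial\theta=0,\qquad\partial\bar\theta=0,\qquad[\partial,\bar\partial]=-\ad[\theta,\bar\theta],
\end{equation}
where the last equation is between operators on equivariant $\fg_\C$-valued functions. Hence, for a parameter $\lambda$, the operators
\begin{equation}\label{lax}
L=\partial+\lambda^{-1}\ad\theta,\qquad\bar L=\bar\partial+\lambda\ad\bar\theta
\end{equation}
commute on such functions.

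\begin{definition}
Fix $c>0$. A harmonic map $f$ is \emph{admissible} if $\langle\theta,\bar\theta\rangle=c/y^2$.
\end{definition}

This says that the energy density is constant. A minimal surface of constant curvature $K<0$ is locally an admissible map with $c=1/(2|K|)$.

\subsection{Normalized jets.}
Set
\[
u_p=y^{p+1}\partial^p\theta:\cP\to\fp_\C,\qquad p\ge0 .
\]
The values of the $u_p$ over $x_0+iy_0$ are the values over $i$ of the corresponding functions for the map $z\mapsto f(x_0+y_0z)$. By \eqref{harm},
\begin{equation}\label{deriv}
y\partial u_p=u_{p+1}-\tfrac{i(p+1)}2u_p,\qquad
y\bar\partial u_p=\tfrac{i(p+1)}2u_p+\Pi_p,
\end{equation}
where $\Pi_p$ is a universal Lie polynomial in $u_0,\dots,u_{p-1},\bar u_0$. The derivatives of $\bar u_p$ are given by the conjugate formulas. Vertical vector fields act on $u_p$ and $\bar u_p$ linearly, through $\ad\mathfrak h$.

\section{The moduli space of admissible maps}\label{sec-mod}

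\begin{prop}\label{moduli}
There are polynomials $Q_{pq}$ in $u_0,\dots,u_{p-1},\bar u_0,\dots,\bar u_{q-1}$, depending only on $N$ and $c$, with the following properties. Let $\cM$ be the set of sequences $(u_p)_{p\ge0}$ in $\fp_\C$ such that
\begin{equation}\label{ident}
\langle u_p,\bar u_q\rangle=Q_{pq}\qquad\text{for all }p,q\ge0 .
\end{equation}

{\bf (1)} The normalized jets of an admissible map belong to $\cM$ at every point of $\cP$.

{\bf (2)} $\cM$ is compact in the product topology.

{\bf (3)} Each point of $\cM$ is the normalized jet, at the frame $(i,1)$, of a unique admissible map $f:\HH\to N$ with $f(i)=o$. In particular, every local admissible map extends to $\HH$.
\end{prop}

\begin{proof}
Put $z=i+s$ and $\bar z=-i+t$, and regard $s,t$ as independent complex variables. Given a harmonic map near $i$, make a complex gauge transformation, trivial at the origin, after which
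\[
\bar\partial=\partial_t,\qquad\partial=\partial_s+\ad A,\qquad A(s,0)=0 .
\]
This is done by solving an ordinary differential equation along $t=0$, and then one in $t$. In this gauge $\theta$ does not depend on $t$, so it equals $\eta(s):=\sum u_ps^p/p!$. Write $\psi(s,t)$ for $\bar\theta$, and put $\bar\eta(t):=\sum\bar u_pt^p/p!$. Then \eqref{harm} becomes
\begin{equation}\label{goursat}
A=\int_0^t[\eta,\psi]\,dt,\qquad\psi=\bar\eta(t)-\int_0^s[A,\psi]\,ds .
\end{equation}
For an arbitrary sequence $(u_p)$, iteration gives a unique formal solution of \eqref{goursat}. Admissibility means
\begin{equation}\label{energy}
\langle\eta(s),\psi(s,t)\rangle=c\Big(1+\frac{s-t}{2i}\Big)^{-2}=:\sum e_{pq}s^pt^q .
\end{equation}
Every term of $\psi-\bar\eta$ contains an integration in $s$ and an integration in $t$. The coefficient of $s^pt^q$ in \eqref{energy} is therefore an equation of the form \eqref{ident}. This defines $Q_{pq}$ and proves (1).

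Now let $(u_p)\in\cM$. Extend the norm of $\fp_\C$ to $\fg_\C$, and choose $\kappa>0$ with $|[X,Y]|^2\le2\kappa|X|^2|Y|^2$. Put
\[
a(s)=\sum a_ps^p,\quad a_p=|u_p|/p!,\qquad\alpha(s)=\int_0^sa .
\]
We write $\ll$ for majorization of coefficients. The series $\Psi=a(t)\big(1-\kappa\alpha(s)\alpha(t)\big)^{-2}$ satisfies
\[
\partial_s\Psi=2\kappa\,a(s)\,\Psi\int_0^t\Psi\,dt,\qquad\Psi(0,t)=a(t).
\]
So \eqref{goursat} gives $\psi\ll\Psi$, and also $\psi-\bar\eta\ll\Psi-a(t)$. The coefficient of $s^pt^p$ in \eqref{energy} now yields
\[
a_p^2\le|e_{pp}|+\sum_{j\ge1}(j+1)\kappa^j\big([s^p]\,a\alpha^j\big)^2,
\]
where $[s^p]$ extracts the coefficient of $s^p$. With $\beta=2\sqrt\kappa$ and the convergent series $b=\sum|e_{pp}|^{1/2}s^p$, this implies
\[
a\ll b+a\,\frac{\beta\alpha}{1-\beta\alpha}.
\]
The $p$-th coefficient on the right involves only $a_0,\dots,a_{p-1}$. By induction $a\ll\hat\alpha'$, where $\hat\alpha$ is the analytic solution of
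\[
\hat\alpha'=b\,\frac{1-\beta\hat\alpha}{1-2\beta\hat\alpha},\qquad\hat\alpha(0)=0 .
\]
This bound does not depend on the point of $\cM$. Since $\cM$ is closed, (2) follows. Moreover, $\eta$, $\psi$ and $A$ converge and are uniformly bounded on a fixed bidisc.

The form $(A+\eta)\,ds+\psi\,dt$ satisfies the Maurer--Cartan equation. On a smaller fixed bidisc it integrates to a holomorphic map $f_\C(s,t)$ into a complexification of $N$ near $o$, which solves the complexified harmonic map equation. The map $\overline{f_\C(\bar t,\bar s)}$ is a solution with the same data $\eta,\bar\eta$, so it coincides with $f_\C$. Hence $f_\C(s,\bar s)$ is an admissible map into $N$ with the prescribed jet, and it is the only one.

We have shown that every germ of an admissible map extends to a hyperbolic disc of a fixed radius. It can therefore be continued along every path, and (3) follows because $\HH$ is simply connected.
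\end{proof}

Thus the compact metrizable space
\[
\mathbf M:=\cM/H
\]
is the set of classes $[f]$ of admissible maps $\HH\to N$ modulo $G$. All covariant derivatives of admissible maps are uniformly bounded. By the Arzel\`a--Ascoli theorem and uniqueness, convergence in $\mathbf M$ is the same as smooth convergence on compact sets, after composition with elements of $G$. In particular, $PSL(2,\R)$ acts continuously on $\mathbf M$ by precomposition.

Fix an admissible map $f:\HH\to N$. Let $\FF$ be the field of fractions of the complex-valued real analytic functions on $\cP$. We shall use two of its subfields:
\begin{itemize}
\item $\FB$, the field of fractions of the real analytic functions on the base $\HH$;
\item $\FL$, the field generated over $\C$ by the components of all $u_p$ and $\bar u_p$.
\end{itemize}
By \eqref{deriv}, $\FL$ is stable under $y\partial$ and $y\bar\partial$.

\begin{lemma}\label{finite}
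There is a nonzero real function $h$, polynomial in the $u_p,\bar u_p$, such that the algebra
\[
\cR=\C[\,y^{\pm1},h^{-1},u_p,\bar u_p:p\ge0\,]\subset\FF
\]
is finitely generated. Here $u_p$ stands for its components.
\end{lemma}

\begin{proof}
Let $r$ be the largest index such that $u_0,\dots,u_r$ are linearly independent somewhere, and let $h=\det(\langle u_i,\bar u_j\rangle)_{0\le i,j\le r}$. Where $h\ne0$, the vector $u_{r+1}$ lies in the span of $u_0,\dots,u_r$. It is therefore determined by the numbers $\langle u_{r+1},\bar u_j\rangle=Q_{r+1,j}$, $j\le r$. By Cramer's rule, $hu_{r+1}$ is a polynomial in the $u_j,\bar u_j$ with $j\le r$.

By \eqref{deriv}, the algebra generated by $y^{\pm1}$, $h^{-1}$ and these $u_j,\bar u_j$ is then stable under $\partial$ and $\bar\partial$. So it contains every $u_p$ and $\bar u_p$.
\end{proof}

A \emph{real point} of $\cR$ is a $\C$-algebra homomorphism $\chi:\cR\to\C$ that commutes with conjugation. Each point of $\cP$ with $h\neq0$ gives one. The next lemma says that all the others also come from globally defined maps.

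\begin{lemma}\label{realpoint}
Let $\chi$ be a real point of $\cR$, and let $\tilde z\in\HH$ have imaginary part $\chi(y)$. Then there are an admissible map $\tilde f:\HH\to N$ and a frame of $\tilde f$ over $\tilde z$ at which the normalized jets are $\chi(u_p)$. Every polynomial relation among $y,u_p,\bar u_p$ that holds on $\cP$ also holds on the frame bundle $\tilde\cP$ of $\tilde f$.
\end{lemma}

\begin{proof}
The equations \eqref{ident} hold in $\cR$, so $(\chi(u_p))\in\cM$, and Proposition~\ref{moduli} provides $\tilde f$.

The fields $y\partial$, $y\bar\partial$ and the vertical fields act on polynomials in $y,u_p,\bar u_p$ by formulas that do not depend on the map. They preserve the ideal of relations on $\cP$, and they span the complexified tangent spaces of $\tilde\cP$. A relation therefore vanishes to infinite order at the chosen frame of $\tilde f$. By analyticity it vanishes on $\tilde\cP$.
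\end{proof}

\section{Vanishing of holomorphic differentials}\label{sec-van}

\begin{definition}\label{def-rec}
An admissible map $f:\HH\to N$ is \emph{recurrent} if it has the following two properties.

{\bf (R1)} There are real numbers $t_n\to\infty$ with $[f(\cdot+t_n)]\to[f]$.

{\bf (R2)} For almost every $x_0\in\R$, there are positive numbers $r_n\to0$ with $[f(x_0+r_n\,\cdot)]\to[f(x_0+\cdot)]$.
\end{definition}

\begin{definition}
A \emph{jet differential} of $f$ of degree $k\ge1$ is an element $q\in\FB$ with $\bar\partial q=0$ and $y^kq\in\FL$.
\end{definition}

The Hopf differential $\langle\theta,\theta\rangle$ is an example. A jet differential is a meromorphic function of $z$ on $\HH$. Indeed, near any point it is a meromorphic function of the two variables $z,\bar z$ that does not depend on the second.

\begin{prop}\label{extend}
If $f$ satisfies {\bf (R1)}, then each jet differential $q$ extends meromorphically to a half-plane $\{y>-\delta\}$ with $\delta>0$.
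\end{prop}

\begin{proof}
We may assume that $q$ is not constant. All derivatives $q^{(j)}$ lie in $\FL(y)$, which has finite transcendence degree by Lemma~\ref{finite}. So there is an $m\ge1$ such that $q,\dots,q^{(m-1)}$ are algebraically independent over $\C$, while
\begin{equation}\label{ode}
\Phi(q,\dots,q^{(m)})=0
\end{equation}
for a nonzero polynomial $\Phi$. Take $\Phi$ of least degree in its last variable. Then $\Phi_m:=\partial\Phi/\partial q^{(m)}$ does not vanish identically along $q$.

\smallskip
\emph{Step 1: the functions $z,q,\dots,q^{(m-1)}$ are algebraically independent.}
Suppose that $\sum_{l=0}^dz^lc_l(q,\dots,q^{(m-1)})=0$, where the $c_l$ are polynomials and $c_d\ne0$. Each $y^{k+j}q^{(j)}$ is a rational function of the normalized jets. So {\bf (R1)} gives $q^{(j)}(z+t_n)\to q^{(j)}(z)$ for $z$ in a dense open set. Evaluate the relation at $z+t_n$, divide by $t_n^d$, and pass to the limit. We get $c_d(q,\dots,q^{(m-1)})=0$, a contradiction.

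\smallskip
\emph{Step 2: the $2m+1$ real functions}
\begin{equation}\label{coords}
y,\qquad\operatorname{Re}q^{(j)},\quad\operatorname{Im}q^{(j)}\quad(0\le j<m)
\end{equation}
\emph{are algebraically independent.}
A polynomial relation among $z,q,\dots,q^{(m-1)}$ and their conjugates remains true when $z$ and $\bar z$ vary independently. Applying Step 1 in each of the two variables shows that the relation is trivial.

\smallskip
\emph{Step 3: translation in the imaginary direction.}
Write $q=P/Q$, with $P,Q$ polynomials in $y,u_p,\bar u_p$. Localize $\cR$ at a nonzero real element, so that $Q$ and $\Phi_m$ become invertible. By Step 2 and generic smoothness, after a further such localization the real form of $\cR$ is smooth, and \eqref{coords} defines a smooth morphism from its spectrum to affine $(2m+1)$-space. The induced map on real points is then a submersion, hence open.

The elements we have inverted are nonzero analytic functions. So some point of $\cP$, lying over $z_0=x_0+iy_0$ say, defines a real point $\chi_0$ of the localized algebra. For small $\delta>0$, openness gives a real point $\chi$ near $\chi_0$ with
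\[
\chi(y)=y_0+\delta,\qquad\chi(q^{(j)})=q^{(j)}(z_0)\quad(0\le j<m).
\]
By \eqref{ode} and the implicit function theorem, we also have $\chi(q^{(m)})=q^{(m)}(z_0)$.

Let $\tilde f$ be the map given by Lemma~\ref{realpoint} for $\tilde z=z_0+i\delta$, and put $\tilde q=P/Q$ on $\tilde\cP$. The equation $\bar\partial q=0$, the vanishing of the vertical derivatives of $q$, and \eqref{ode} are polynomial relations once denominators are cleared. They therefore hold for $\tilde q$. So $\tilde q$ is a meromorphic function on \emph{all} of $\HH$.

The functions $\tilde q(z+i\delta)$ and $q(z)$ solve the autonomous equation \eqref{ode}. They have the same $m$-jet at $z_0$, where $\Phi_m\ne0$, so they agree near $z_0$. Thus $\tilde q(z+i\delta)$ is the required extension.
\end{proof}

\begin{theorem}\label{vanish}
Every jet differential of a recurrent map is zero.
\end{theorem}

\begin{proof}
Write $y^kq=P(u,\bar u)/Q(u,\bar u)$ with polynomials $P$ and $Q$. By Proposition~\ref{extend}, we can choose $x_0$ as in {\bf (R2)} such that $q$ is holomorphic near $x_0$.

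Take any frame over a point $x_0+z$. By {\bf (R2)}, its normalized jet is the limit of the normalized jets at suitable frames over $x_0+r_nz$. At these frames,
\[
P=(r_n\operatorname{Im}z)^k\,q(x_0+r_nz)\,Q .
\]
The right side tends to $0$, because $k\ge1$ and $Q$ is bounded on $\cM$. Hence $P=0$ on $\cP$.
\end{proof}

\section{Rationality of recurrent maps}\label{sec-rat}

In this section $f$ is recurrent, and $\fg'$ is one of the ideals $\fg_c,\fg_n$. Let $\cE=\fg'_\C\otimes\FF$. The operators \eqref{lax} act on $\cE[\lambda^{\pm1}]$. This space has two natural forms over smaller fields.
\begin{itemize}
\item The equivariant elements form a $\FB$-space $\cE_\FB$. They are the meromorphic sections of the bundle $E=\cP\times_H\fg'_\C$, which is trivial over $\HH$. On $\cE_\FB[\lambda^{\pm1}]$, the operators $L$ and $\bar L$ commute.
\item Put $\cE_\FL=\fg'_\C\otimes\FL$. Then $\cE_\FL[\lambda^{\pm1}]$ is stable under $yL$ and $y\bar L$.
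\end{itemize}
A basis of either form is an $\FF$-basis of $\cE$. We shall produce jet differentials by computing the same quantity in both forms.

The first lemma says that $f$ has finite uniton number.

\begin{lemma}\label{uniton}
The $\FB$-span $\cV$ of all $L^a\bar L^b\cE_\FB$, $a,b\ge0$, is a finite-dimensional subspace of $\cE_\FB[\lambda^{\pm1}]$.
\end{lemma}

\begin{proof}
For each vector $e$ of a fixed basis of $\cE_\FB$, take the relation of least order
\[
L^re+a_1L^{r-1}e+\dots+a_re=0,\qquad a_j\in\FB(\lambda).
\]
Let $\sigma$ be the maximum of $0$ and of all the numbers $-\ord_{\lambda=0}(a_j)/j$, over all these relations. Choose a root $\mu$ of $\lambda$ such that $\lambda^\sigma$ is a power of $\mu$. For a field $F$, let $\cO_F$ be the local ring of $F(\mu)$ at $\mu=0$. Put $T=\lambda^\sigma L$. Then
\begin{equation}\label{companion}
T^re=-\sum_{j=1}^r\lambda^{j\sigma}a_j\,T^{r-j}e,\qquad\lambda^{j\sigma}a_j\in\cO_\FB .
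\end{equation}
So the smallest $T$-stable $\cO_\FB$-module $\Lambda$ containing $\cE_\FB$ is finitely generated. It is also stable under $\bar L$, since $\bar L$ commutes with $T$ and preserves $\cO_\FB\cE_\FB$.

Suppose that $\sigma>0$. Then $T$ induces a $\FB$-linear endomorphism $T_0$ of $\Lambda/\mu\Lambda$. We make three observations.

First, $T_0$ is not nilpotent. Otherwise $T^je\to0$ in the $\mu$-adic topology for every $e$. But take $e$ whose relation attains the value $\sigma$, and consider the lattice with basis $e,\dots,T^{r-1}e$. By \eqref{companion}, $T$ acts on its reduction modulo $\mu$ by a companion matrix that is not nilpotent, with cyclic vector $e$. So $T^je$ does not tend to $0$.

Second, $\bar L$ induces a $\bar\partial$-connection on $\Lambda/\mu\Lambda$ that commutes with $T_0$. Hence the functions $q_k=\tr T_0^k\in\FB$ satisfy $\bar\partial q_k=0$.

Third, $y^kq_k\in\FL$. To see this, note that $\cO_\FF\Lambda$ is the smallest $yT$-stable $\cO_\FF$-module containing $\cE$. It is therefore also generated by the smallest $yT$-stable $\cO_\FL$-module $\Lambda'$ containing $\cE_\FL$. The elements of $\Lambda'$ have bounded pole order, so $\Lambda'$ is a lattice. In a basis of $\Lambda'$, the matrix of $yT_0$ has entries in $\FL$.

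Thus the $q_k$ are jet differentials, and they are not all zero. This contradicts Theorem~\ref{vanish}. So $\sigma=0$, and the elements of $L^a\cE_\FB$ have poles at $\lambda=0$ of order bounded independently of $a$.

Conjugation, combined with $\lambda\mapsto1/\bar\lambda$, shows that the elements of $\bar L^b\cE_\FB$ have bounded degree in $\lambda$. Now $\bar L$ does not increase the pole order at $0$, $L$ does not increase the degree, and the two commute. Hence only finitely many powers of $\lambda$ occur in $\cV$.
\end{proof}

\begin{prop}\label{rational}
On some open disc, $E$ has a frame in which the connection matrices and the matrices of $\ad\theta$ and $\ad\bar\theta$ are rational functions of $z$ and $\bar z$.
\end{prop}

\begin{proof}
Put
\[
W=\cV\cap\cE_\FB[\lambda],\qquad W'=\cV\cap\cE_\FB[\lambda^{-1}],\qquad\cV'=\lambda^{-1}\cV+\cV+\lambda\cV .
\]
On a small disc where all ranks are constant, these are vector bundles, and $W\cap W'=E$. The operators $L,\bar L$ define a flat connection on $\cV'$. We trivialize $\cV'$ by parallel sections, so that $L=\partial_z$ and $\bar L=\partial_{\bar z}$. Then $\cV$ is a constant subspace, and the maps $\lambda^{\pm1}:\cV\to\cV'$ are constant. Since $W$ is stable under $\bar L$, it is a holomorphic curve $W(z)$ in a Grassmannian. We claim that this curve is rational.

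Let $k$ be the rank of $W$. Let $w$ generate the line $\FF\cdot\bigwedge^kW$, and take the relation of least order
\[
L^rw+a_1L^{r-1}w+\dots+a_rw=0,\qquad a_j\in\FF .
\]
Following Wilczynski, write
\[
\partial^r+a_1\partial^{r-1}+\dots+a_r=D^r+b_2D^{r-2}+\dots+b_r,\qquad D=\partial+a_1/r .
\]
Multiplying $w$ by a function conjugates both this operator and $D$ by that function. So the $b_j$ do not depend on the choice of $w$. We compute them in three ways.

Choosing $w\in\bigwedge^kW$ shows that $b_j\in\FB$. Choosing $w$ holomorphic on the disc shows that $\bar\partial b_j=0$. Finally, $\FF\cV$ is the smallest $\FF$-subspace that contains $\cE$ and is stable under $yL$ and $y\bar L$. So $\FF\cV$ and $\FF W$ are defined over $\FL$, and we may choose $w$ defined over $\FL$. As $y^jL^j$ is a polynomial in $yL$ with constant coefficients, we get $a_j\in y^{-j}\FL$. Since $\partial(y^{-j}\FL)\subset y^{-j-1}\FL$, we also get $b_j\in y^{-j}\FL$.

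Thus the $b_j$ are jet differentials, and they vanish by Theorem~\ref{vanish}. On a smaller disc, rescale a holomorphic $w$ so that $a_1=0$. Then $\partial_z^rw=0$, so $w$ is a polynomial. This proves the claim. By conjugation, $W'$ depends rationally on $\bar z$.

It follows that $E=W\cap W'$ has a frame $(s_a)$ whose coordinates are rational in $z,\bar z$. The sections $\lambda^{\pm1}s_a$, $Ls_a$ and $\bar Ls_a$ then have rational coordinates as well. The sections $\lambda^{-1}s_a,s_a,\lambda s_a$ are linearly independent. So the coefficients of $Ls_a$ and $\bar Ls_a$ with respect to them are rational. By \eqref{lax}, these coefficients are the entries of the matrices in the statement.
\end{proof}

\begin{coro}\label{traces}
The trace on $\fg'_\C$ of any word in the operators $\ad u_p$ and $\ad\bar u_p$ is constant on $\cP$.
\end{coro}

\begin{proof}
Such a trace $\phi$ is a bounded real analytic function on $\HH$. By Proposition~\ref{rational}, it is a rational function of $x$ and $y$. Being bounded, it has no pole along the line $y=0$. So it is continuous at all but finitely many points of that line. Choose such a point $x_0$ as in {\bf (R2)}. Then
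\[
\phi(x_0+z)=\lim\phi(x_0+r_nz)=\phi(x_0)\qquad\text{for all }z\in\HH .\qedhere
\]
\end{proof}

\section{Classification of recurrent maps}\label{sec-class}

\begin{theorem}\label{recurrent}
A recurrent admissible map is totally geodesic. Its components in the Euclidean factor and in the factor of compact type are constant.
\end{theorem}

\begin{proof}
The coordinates of the $\fp_0$-component of $\theta$ are jet differentials of degree one. So the Euclidean component of $f$ is constant.

Let $\fg'=\fg_n$ and $\epsilon=1$, or $\fg'=\fg_c$ and $\epsilon=-1$. The Killing form and the Cartan involution give $\fg'_\C$ an $H$-invariant Hermitian inner product for which $(\ad u)^*=\epsilon\ad\bar u$ for $u\in\fp_\C$. Let $\cA$ be the unital algebra of $\operatorname{End}(\fg'_\C)$-valued functions on $\cP$ generated by all $\ad u_p$ and $\ad\bar u_p$.

For $a\in\cA$, the function $\tr(aa^*)$ is constant by Corollary~\ref{traces}. So evaluation at any one point is injective on $\cA$, and $\cA$ is a finite-dimensional $C^*$-algebra. By \eqref{deriv}, the horizontal fields $y\partial_x$ and $y\partial_y$ are $*$-derivations of $\cA$. Such derivations are inner. Thus there are skew-Hermitian elements $\xi,\zeta\in[\cA,\cA]$ with
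\[
y\partial_x=[\xi,\cdot\,],\qquad y\partial_y=[\zeta,\cdot\,]\qquad\text{on }\cA .
\]

Write $f_x=\theta+\bar\theta$ and $f_y=i(\theta-\bar\theta)$, and put $S_1=y\ad f_x$, $S_2=y\ad f_y$. These lie in $\cA$ and satisfy $S_j^*=\epsilon S_j$. In real form, \eqref{harm} reads
\[
[\partial_x,\partial_y]=-\ad[f_x,f_y],\qquad\partial_xf_y=\partial_yf_x,\qquad\partial_xf_x+\partial_yf_y=0 .
\]
Using $[y\partial_x,y\partial_y]=-y\partial_x+y^2[\partial_x,\partial_y]$, we obtain
\begin{equation}\label{nahm}
[\zeta,\xi]=\xi+[S_1,S_2],\qquad[\zeta,S_1]=S_1+[\xi,S_2],\qquad[\zeta,S_2]=S_2-[\xi,S_1].
\end{equation}
The first equation holds at first modulo the center of $\cA$. It holds exactly because all its terms lie in $[\cA,\cA]$.

Let $(a,b)=\tr(ab)$ and $\tau=(\xi,[S_1,S_2])$. Pairing the three equations with $\xi$, $S_1$, $S_2$, respectively, gives
\[
(S_1,S_1)=(S_2,S_2)=\tau=-(\xi,\xi)\ge0 .
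\]
If $\epsilon=-1$, then $(S_j,S_j)\le0$. Hence $S_1=S_2=0$, and the component of compact type is constant.

Let $\epsilon=1$. Invariance of $\tau$ under conjugation gives
\[
0=([\zeta,\xi],[S_1,S_2])-([\xi,S_2],[\zeta,S_1])+([\xi,S_1],[\zeta,S_2]).
\]
Substituting \eqref{nahm}, and using $([\zeta,a],a)=0$, we get
\[
0=([\zeta,\xi],[\zeta,\xi])-([\zeta,S_1],[\zeta,S_1])-([\zeta,S_2],[\zeta,S_2]).
\]
Here $[\zeta,\xi]$ is skew-Hermitian and the $[\zeta,S_j]$ are Hermitian. So all three terms are nonpositive, and $[\zeta,S_j]=0$. Since $\ad$ is injective on $\fg_n$, this means that $\partial_y(yf_x)=\partial_y(yf_y)=0$. Together with harmonicity, we have
\[
\partial_yf_x=-f_x/y,\qquad\partial_yf_y=-f_y/y,\qquad\partial_xf_x=f_y/y .
\]
These are the equations $\nabla df=0$ for the metric $|dz|^2/y^2$.
\end{proof}

\begin{coro}\label{measure}
Let $\nu$ be a probability measure on $\mathbf M$ that is invariant under all the maps $z\mapsto x_0+rz$, with $x_0\in\R$ and $r>0$. Then $\nu$-almost every class is totally geodesic.
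\end{coro}

\begin{proof}
Poincar\'e recurrence for $z\mapsto z+1$ gives {\bf (R1)} almost everywhere. Poincar\'e recurrence for $z\mapsto z/2$ gives the condition in {\bf (R2)} for $x_0=0$ almost everywhere. By translation invariance and Fubini's theorem, {\bf (R2)} itself then holds almost everywhere. Now apply Theorem~\ref{recurrent}.
\end{proof}

\section{Closed surfaces and the values of the curvature}\label{sec-prob}

\begin{proof}[Proof of Theorem~\ref{main1}]
We may assume that $f$ is nonconstant and, after passing to a double cover, that $\Sigma=\Gamma\backslash\HH$ for a lattice $\Gamma\subset PSL(2,\R)$. Let $\hat H$ be the full isotropy group of $o$ in $\Isom(N)$. It is compact, and its action on $\mathbf M$ commutes with that of $PSL(2,\R)$.

The map $g\mapsto[f\circ g]$ descends to an equivariant map $\Gamma\backslash PSL(2,\R)\to\mathbf M/\hat H$. Push the invariant probability measure forward, and lift it to $\mathbf M$ by averaging over $\hat H$. The result is invariant under $PSL(2,\R)$. By Corollary~\ref{measure}, $f\circ g$ is totally geodesic for some $g$. Hence so is $f$.

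A closed minimal surface of constant negative curvature in a locally symmetric space develops to an equivariant admissible map into the simply connected model. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
The extension is provided by Proposition~\ref{moduli}. Put $f_{x,y}(z)=f(x+yz)$. Let $\nu_\delta$ be the image under $(x,y)\mapsto[f_{x,y}]$ of the normalized measure $dx\,dy/y$ on $I\times[\delta,1]$.

Precomposition with $z\mapsto z+t$ replaces $(x,y)$ by $(x+yt,y)$. Precomposition with $z\mapsto rz$ replaces it by $(x,ry)$. In either case $\nu_\delta$ changes by $O(1/\log(1/\delta))$ in total variation. So every weak limit $\nu$ of the $\nu_\delta$, as $\delta\to0$, satisfies the hypothesis of Corollary~\ref{measure}.

The function $[f]\mapsto|\nabla df|^2(i)$ is continuous on $\mathbf M$ and has integral zero for every such $\nu$. This proves \eqref{mean}. The support of $\nu$ lies in the closure of the classes $[f_{x,y}]$, so this closure contains a totally geodesic map.

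A totally geodesic map of $\HH$ pulls the metric back to a parallel form, which is a constant multiple of the hyperbolic metric. If the map is admissible with $c=1/(2|K|)$, its image is therefore a totally geodesic plane of curvature $K$. Conversely, such a plane is itself minimal.
\end{proof}

Totally geodesic hyperbolic planes in $N$ come from homomorphisms $\mathfrak{sl}(2,\R)\to\fg_n$, and these fall into finitely many conjugacy classes. If such a homomorphism respects the Cartan decompositions and sends $\operatorname{diag}(1,-1)$ to $X\in\fp$, the plane has curvature $-4/|X|^2$. So the answer to {\bf Problem 2} is a finite, computable list.

\begin{example}
Give $SL(n,\R)/SO(n)$ or $SL(n,\C)/SU(n)$ the metric $|X|^2=\frac12\tr X^2$. The negative constants that occur as the curvature of a minimal surface are exactly
\[
K=-4\Big/\sum_j\binom{n_j+1}{3},
\]
where $n=n_1+\dots+n_l$ runs over the partitions of $n$ other than $1+\dots+1$.
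\end{example}

\begin{example}\label{ex-quadric}
Let $N=SO_0(2,n)/(SO(2)\times SO(n))$, $n\ge4$, be the noncompact dual of the hyperquadric, scaled so that its least sectional curvature is $-4$. The nontrivial irreducible summands of $\R^{2,n}$ under a copy of $\mathfrak{sl}(2,\R)$ have dimensions $(2,2)$, $(3)$, $(3,3)$ or $(5)$. The corresponding values of $\tr X^2$ are $4$, $8$, $16$ and $40$. Hence the possible negative curvatures are exactly
\[
-4,\qquad-2,\qquad-1,\qquad-2/5 .
\]
By contrast, in the compact hyperquadric the number of positive values grows with $n$ {\rm\cite{CXX}}.
\end{example}

The measure-theoretic form of the result also applies in higher dimensions. We use Sampson's theorem \cite{Sampson}: a harmonic map from a compact K\"ahler manifold to a locally symmetric space of noncompact type is pluriharmonic.

\begin{coro}\label{ball}
A minimal isometric immersion of a closed complex hyperbolic manifold into a locally symmetric space of noncompact type is totally geodesic.
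\end{coro}

\begin{proof}
Let $f:\C H^m\to N$ be the lift of the immersion, and let $\Gamma\subset PU(m,1)$ be the fundamental group. Fix a complex geodesic $\iota:\HH\to\C H^m$. By Sampson's theorem, each map $f\circ g\circ\iota$, $g\in PU(m,1)$, is admissible, with a constant $c$ independent of $g$.

The Haar measure of $\Gamma\backslash PU(m,1)$ is invariant under the subgroup preserving $\iota(\HH)$. As in the proof of Theorem~\ref{main1}, it yields an invariant probability measure on $\mathbf M$. So $f\circ g\circ\iota$ is totally geodesic for almost every $g$, and by continuity for every $g$. Every tangent vector $v$ is tangent to a complex geodesic, so $\nabla df(v,v)=0$.
\end{proof}

We end with two questions that our method does not settle.

\medskip
\noindent{\bf Question 1.} Theorem~\ref{main2} does not classify the complete surfaces that fail to be recurrent, such as \eqref{root}. Do they all have finite uniton number, and are they algebraic?

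\medskip
\noindent{\bf Question 2.} Does Theorem~\ref{main1} hold for minimal isometric immersions of closed real hyperbolic manifolds of dimension at least three? Our argument depends on holomorphic differentials, and we know no substitute for them there.

\begin{thebibliography}{99}\small
\bibitem{BO} S. Bando and Y. Ohnita, \emph{Minimal 2-spheres with constant curvature in $P_n(\C)$}, J. Math. Soc. Japan 39 (1987).
\bibitem{BJRW} J. Bolton, G. R. Jensen, M. Rigoli and L. M. Woodward, \emph{On conformal minimal immersions of $S^2$ into $\C P^n$}, Math. Ann. 279 (1988).
\bibitem{Bryant} R. L. Bryant, \emph{Minimal surfaces of constant curvature in $S^n$}, Trans. Amer. Math. Soc. 290 (1985).
\bibitem{Calabi} E. Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. 58 (1953).
\bibitem{CM} S. T. Chan and N. Mok, \emph{Asymptotic total geodesy of local holomorphic curves exiting a bounded symmetric domain and applications to a uniformization problem for algebraic subsets}, J. Differential Geom. 120 (2022).
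\bibitem{CXX} Q.-S. Chi, Z. Xie and Y. Xu, \emph{Structure of minimal 2-spheres of constant curvature in the complex hyperquadric}, arXiv:1903.11641.
\bibitem{CU} L. Clozel and E. Ullmo, \emph{Correspondances modulaires et mesures invariantes}, J. Reine Angew. Math. 558 (2003).
\bibitem{Corlette} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).
\bibitem{DPW} J. Dorfmeister, F. Pedit and H. Wu, \emph{Weierstrass type representation of harmonic maps into symmetric spaces}, Comm. Anal. Geom. 6 (1998).
\bibitem{JJ} Z. Jie and X. Jiao, \emph{Veronese classification of constant-curvature minimal two-spheres in complex hyperquadrics}, arXiv:2611.34191.
\bibitem{Katz} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970).
\bibitem{KM} K. Kenmotsu and K. Masuda, \emph{On minimal surfaces of constant curvature in two-dimensional complex space form}, J. Reine Angew. Math. 523 (2000).
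\bibitem{Kronheimer} P. B. Kronheimer, \emph{Instantons and the geometry of the nilpotent variety}, J. Differential Geom. 32 (1990).
\bibitem{Mok} N. Mok, \emph{Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric}, J. Eur. Math. Soc. 14 (2012).
\bibitem{Sampson} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49 (1986).
\bibitem{Uhlenbeck} K. Uhlenbeck, \emph{Harmonic maps into Lie groups: classical solutions of the chiral model}, J. Differential Geom. 30 (1989).
\bibitem{Umehara} M. Umehara, \emph{Diastases and real analytic functions on complex manifolds}, J. Math. Soc. Japan 40 (1988).
\end{thebibliography}

\end{document}
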